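\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\setlist[enumerate]{leftmargin=22pt,label=(\alph*)}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\ind}{\mathbf{1}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\mass}{\mathsf{m}}
\newcommand{\PF}{\mathsf{Z}_\e}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Hs}{\mathcal{L}}
\newcommand{\bc}{\beta_{\mathrm c}}
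\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{A circle law for the Fisher zeros of the planar directed polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We locate the complex-temperature zeros of the point-to-plane partition function of the Brownian directed polymer in $2+1$ dimensions, up to and including the critical window. Let $\e$ be the correlation length of the environment, and measure the inverse temperature in units of its critical value. As $\e\to0$, the zeros leave every compact subset of the open unit disk. Order $|\log\e|$ of them lie within distance $O(1/|\log\e|)$ of the unit circle, with uniformly distributed angles and a deterministic radial profile. Near each point of the circle, the partition function converges, up to a random constant factor, to a random entire function. Its law is the same at all non-real points and does not depend on the covariance profile of the environment.
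\end{abstract}
\maketitle

\section{Introduction}

Since the work of Yang and Lee \cite{YL52} and Fisher \cite{Fis65}, phase transitions have been understood through the complex zeros of partition functions. The zeros in the inverse temperature are called Fisher zeros. In a disordered system they form a random point process, which is hard to study because positivity is lost off the real axis. A detailed picture is available for mean-field models. Derrida \cite{Der91} predicted the distribution of the zeros of the random energy model, and Kabluchko and Klimovsky \cite{KK14a,KK14b} proved it and found the local statistics.

The directed polymer in $2+1$ dimensions is a finite-dimensional disordered system whose transition is well understood at real temperatures. When the inverse temperature is scaled logarithmically, the point-to-plane partition function is asymptotically log-normal below a critical value, and tends to zero from that value on \cite{CSZ17}. In a window around the critical value, spatial averages of partition functions converge to the stochastic heat flow \cite{CSZ23,Tsa24}. These results leave open where the Fisher zeros are, how many there are, and whether they approach the critical point at all.

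In this paper we answer these questions for the Brownian polymer in a Gaussian environment. The zeros closest to the origin condense on the whole circle through the critical point.

We first define the model. Let $\xi$ be a spacetime white noise on $\R\times\R^2$. Fix a smooth, compactly supported probability density $\varphi$ on $\R^2$, and let $\xi_\e$ be the convolution of $\xi$ in space with $\e^{-2}\varphi(\cdot/\e)$. Its spatial covariance is $\Phi_\e:=\e^{-2}\Phi(\cdot/\e)$, where $\Phi(x):=\int\d y\,\varphi(x+y)\varphi(y)$. With $\gamma$ denoting Euler's constant, set
\begin{align}\label{e.Lambda}
\Lambda=\Lambda_\e:=\log\frac4{\e^2}-2\gamma-2\int_{\R^4}\d x\,\d y\,\Phi(x)\log|x-y|\,\Phi(y),
\qquad \bc:=\sqrt{4\pi/\Lambda}.
\end{align}
For a planar Brownian motion $B$ started at $0$, the point-to-plane partition function is
\begin{align*}
\PF(\omega):=\mathbb{E}_{\mathrm{BM}}\Big[\exp\Big(\omega\bc\int_0^1\d t\,\xi_\e(t,B_t)-\tfrac12\omega^2\bc^2\Phi_\e(0)\Big)\Big],\qquad\omega\in\C.
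\end{align*}
It is a random entire function with $\PF(0)=1$, and the critical point is $\omega=1$. The second term in the exponent does not affect the zeros. Zeros are always counted with multiplicity.

Our main result is the following circle law.

\begin{thm}\label{t.main}
There is a nonzero Borel measure $\nu$ on $\R$, independent of $\varphi$ and finite on every half-line $(-\infty,x]$, with the following property. For every bounded continuous $f:(\R/2\pi\Z)\times\R\to\R$ that vanishes when its second argument is large,
\begin{align}\label{e.main}
\frac1\Lambda\sum_{\omega:\,\PF(\omega)=0}f\big(\arg\omega,\Lambda\log|\omega|\big)
\longrightarrow\int_0^{2\pi}\d\psi\int_\R\nu(\d x)\,f(\psi,x)
\quad\text{in }L^1(\P),\text{ as }\e\to0.
\end{align}
Moreover, $\nu((-\infty,-R])$ decays faster than any power of $R$ as $R\to\infty$. For every $\delta\in(0,1)$, the probability that $\PF$ has a zero in $\{|\omega|\le1-\Lambda^{\delta-1}\}$ tends to $0$.
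\end{thm}

Since $\nu\neq0$, for every large fixed $x$, the set of zeros in $\{|\omega|\le1+x/\Lambda\}$ converges in probability to the unit circle in the Hausdorff distance. In particular, the Fisher zeros pinch the real axis at the critical point.

The measure $\nu$ comes from a local limit. We state this limit modulo constant factors, which have no effect on zeros.

\begin{defn}\label{d.proj}
For a function $f$ on $\C^d$, let $\norm f_{(R)}$ be the supremum of $|f|$ on the polydisk of radius $R$ about $0$. Let $\mathcal P_d$ be the set of entire functions $f\not\equiv0$ on $\C^d$, modulo multiplication by nonzero constants. Write $[f]$ for the class of $f$, and set
\begin{align*}
\operatorname{dist}([f],[g]):=\min_{|c|=1}\sum_{R=1}^\infty2^{-R}\wedge\Big\Vert\frac{cf}{\norm f_{(1)}}-\frac g{\norm g_{(1)}}\Big\Vert_{(R)}.
\end{align*}
\end{defn}

The space $\mathcal P_d$ is complete and separable. By Hurwitz's theorem, convergence in $\mathcal P_1$ implies vague convergence of the zeros.

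\begin{thm}\label{t.local}
For every $\psi\in\R$, the class of $z\mapsto\PF(e^{i\psi+z/\Lambda})$ converges in law in $\mathcal P_1$ as $\e\to0$, and the limit does not depend on $\varphi$. The limiting law is the same for all $\psi\notin\pi\Z$; let $[F]$ have this law.
\begin{enumerate}
\item The convergence holds jointly for finitely many distinct $\psi\in(0,\pi)$, and the limits are independent.
\item The law of $[F]$ is invariant under $z\mapsto z+iy$, $y\in\R$.
\item The zeros $x+iy$ of $F$ have intensity $\nu(\d x)\,\d y$, with $\nu$ as in Theorem~\ref{t.main}.
\end{enumerate}
\end{thm}

The case $\psi=0$ gives the scaling limit of the zeros at the critical point itself. We do not obtain a formula for $\nu$, and we do not describe the zeros with $\Lambda(|\omega|-1)\to\infty$.

\subsection{Domination, small times, proof ideas}
The moments at a complex inverse temperature $\beta$ are dominated by those at $|\beta|$. Hence the known bounds at the real critical point hold along the entire critical circle. Second moments can be computed there: two replicas with parameters $\omega$ and $\omega'$ keep interacting in the limit only when $\omega\omega'=1+O(1/\Lambda)$. We turn these facts into convergence in law for spatially averaged partition functions by Lindeberg's replacement over short time intervals. This method is due to Tsai \cite{Tsa24}, who applied it to positive flows and remarked that matching two moments should suffice.

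Averages do not determine the zeros of $\PF$. The polymer starts from a point, and order $\Lambda$ time scales contribute to $\PF$, with a divergent total variance. Each scale could create zeros. In Section~\ref{s.small} we show that the small times contribute a factor with no zeros in the window, except on an event whose probability decays faster than any power of the scale index. There is no polymer measure at complex temperature, so we control the normalized endpoint density in a norm built from two independent copies. The same estimate gives moment bounds for the number of zeros.

It remains to show that zeros exist, since the limit could a priori be an exponential. Here we use the symmetries of the limit. They make a zero-free function part of a real one-parameter family of zero-free functions, and a lemma of Hartogs type extends the absence of zeros to complex values of the parameter. Two applications produce a stationary, zero-free entire function of order at most two whose correlations decay. Such a function is deterministic, which contradicts the variance formula.

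\subsection{Related literature}
Polymers with complex weights were studied by Cook and Derrida \cite{CD90}, and their free energy on trees was obtained in \cite{DES93,MM23}. See \cite{LRV15} for complex Gaussian multiplicative chaos. The form of Theorem~\ref{t.main} resembles the concentration of the zeros of Kac polynomials near the unit circle \cite{SV95}, with $\Lambda$ in the role of the degree. For the planar polymer at the real critical point, the moments were found in \cite{BC98,GQT21}, and recent universality results for positive models are in \cite{DHP26,Sur26}. Factorizations of the partition function over time scales appear, at real temperature, in \cite{CSZ17,CD24,B+26}. To our knowledge, the zeros of this model have not been located before.

\subsection*{Outline}
Section~\ref{s.tools} collects moment estimates. Section~\ref{s.small} treats the small times and Section~\ref{s.avg} the averaged partition functions. Section~\ref{s.local} establishes the local limit, and Section~\ref{s.circle} proves Theorem~\ref{t.main} and Theorem~\ref{t.local}(c). Three technical lemmas are proven in the appendix.

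\section{Notation and tools}\label{s.tools}

Throughout, $\e$ is small. We write $c$ for a positive finite constant that may change between occurrences. It may depend on $\varphi$ and on parameters declared fixed, but not on $\e$ or $\psi$.

\subsection{Moments and domination}
Let $\hk_t(x):=e^{-|x|^2/2t}/(2\pi t)$. For $\beta\in\C$, define the point-to-point partition function through the Brownian bridge from $(s,x)$ to $(t,y)$:
\begin{align*}
Z^\beta_{s,t}(x,y):=\hk_{t-s}(y-x)\,\mathbb E_{\mathrm{bridge}}\Big[\exp\Big(\beta\int_s^t\d r\,\xi_\e(r,B_r)-\tfrac12\beta^2\Phi_\e(0)(t-s)\Big)\Big].
\end{align*}
Put $W^\beta_{s,t}(x,y):=Z^\beta_{s,t}(x,y)-\hk_{t-s}(y-x)$. Kernels act to the left, $fZ:=\int\d x\,f(x)Z(x,\cdot)$, and $\mass(f):=\int f$ denotes the mass. We have $Z^\beta_{r,s}Z^\beta_{s,t}=Z^\beta_{r,t}$ and $\overline{Z^\beta}=Z^{\bar\beta}$, and kernels over disjoint time intervals are independent. For fixed $\e$, all moments of $Z^\beta/\hk$ are bounded locally uniformly in $\beta$. The functions of $\beta$ below are therefore holomorphic with values in $L^n(\P)$, and we use the almost surely holomorphic versions given by their Taylor series.

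For independent bridges $B^1,\ldots,B^n$, let $I_{ij}:=\int_0^t\d r\,\Phi_\e(B^i_r-B^j_r)\ge0$. Gaussian integration and inclusion--exclusion give
\begin{align}
\E\prod_{i=1}^nZ^{\beta_i}_{0,t}(x_i,y_i)&=\prod_{i=1}^n\hk_t(y_i-x_i)\cdot\mathbb E_{\mathrm{bridge}}\prod_{i<j}e^{\beta_i\beta_jI_{ij}},\label{e.Zmom}\\
\E\prod_{i=1}^nW^{\beta_i}_{0,t}(x_i,y_i)&=\prod_{i=1}^n\hk_t(y_i-x_i)\cdot\mathbb E_{\mathrm{bridge}}\sum_\Gamma\prod_{ij\in\Gamma}\big(e^{\beta_i\beta_jI_{ij}}-1\big),\label{e.Wmom}
\end{align}
where $\Gamma$ runs over the graphs on $\{1,\ldots,n\}$ with no isolated vertex. When every $\beta_i$ equals $\sqrt\kappa>0$, denote these nonnegative kernels by $\Q^{n,\e}_\kappa(t)$ and $\W^{n,\e}_\kappa(t)$. Thus $\Q^{n,\e}_\kappa(t)=e^{tH}$, where
\begin{align}\label{e.H}
H:=\tfrac12\Delta+\kappa\sum_\alpha v_\alpha^2,\qquad v_\alpha:=\Phi_\e(x_i-x_j)^{1/2}\ \text{ for a pair }\alpha=\{i,j\}.
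\end{align}
If $|\beta_i|^2\le\kappa$ for all $i$, then \eqref{e.Zmom} and \eqref{e.Wmom} are bounded in absolute value by $\Q^{n,\e}_\kappa(t)$ and $\W^{n,\e}_\kappa(t)$. We call this property \textbf{domination}. We say that $\beta$ has \textbf{level at most $x$} if $|\beta|\le\bc e^{x/\Lambda}$. In that case
\begin{align}\label{e.level}
4\pi/|\beta|^2\ge\Lambda-2x.
\end{align}

We use the following known results about real temperatures.

\begin{prop}\label{p.known}
Fix $n\ge2$.
\begin{enumerate}
\item For pairs $\alpha\ne\alpha'$, the operators $v_\alpha(1-\frac12\Delta)^{-1}v_{\alpha'}$ on $L^2(\R^{2n})$ are bounded uniformly in $\e\in(0,1]$.
\item Fix $b\in\R$ and let $\kappa=2\pi|\log\e|^{-1}+b|\log\e|^{-2}$. As $\e\to0$, the operators $\Q^{n,\e}_\kappa(t)$ converge strongly on $L^2(\R^{2n})$ to a semigroup $\Q^n(t)$. Hence $\W^{n,\e}_\kappa(t)$ also converges strongly, to a limit $\W^n(t)$.
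\item Fix $p\in(2,\infty)$ and let $\norm f_{p,1}$ be the $L^p(\R^{2n})$ norm of $e^{|x|_1}f(x)$. For $t\le1$ and even $n$,
\begin{align*}
\norm{\Q^n(t)f}_{p,1}\le c\norm f_{p,1},\qquad
|\ip{f,\W^n(t)g}|\le c\,t^{\frac{n+2}4(1-\frac2p)}\norm f_{p,1}\norm g_{p,1}.
\end{align*}
\end{enumerate}
\end{prop}

Parts (a) and (b) are from \cite{GQT21}. Part (a) rests on an inequality of \cite{DFT94} and is stated in this form, up to a dilation, in \cite[Section~4.1]{Tsa24}. Part (b) follows from the strong resolvent convergence in \cite[Theorem~1.6]{GQT21}. Part (c) is \cite[Section~2.1 and Lemma~3.1]{Tsa24}. Given $x$, for $b$ large, the $\kappa$ in Part (b) dominates every $\beta$ of level at most $x$.

The next lemma extends the two-body limit of \cite{AGHH88,BC98} to complex couplings. It is proven in the appendix.

\begin{lem}\label{l.two}
Fix $x\in\R$. Let $\kappa_\e\in\C\setminus\{0\}$ satisfy $|\kappa_\e|\le\bc^2e^{2x/\Lambda}$ and $\Lambda-4\pi/\kappa_\e\to\theta\in\C\cup\{\infty\}$. Then $\exp(t(\frac12\Delta+\kappa_\e\Phi_\e(x_1-x_2)))$ converges strongly on $L^2(\R^4)$ to a limit that depends only on $t$ and $\theta$. For $\theta=\infty$ the limit is the heat semigroup. For $\theta=0$, the center of mass evolves by its heat semigroup, and the relative coordinate $r=x_1-x_2$ by the kernel
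\begin{align}\label{e.two}
\hk_{2t}(r-r')+4\pi\int_{0<a<b<t}\d a\,\d b\;\hk_{2a}(r)\,\mathsf j(b-a)\,\hk_{2(t-b)}(r'),\qquad\mathsf j(t):=\int_0^\infty\d u\,\frac{t^{u-1}}{\Gamma(u)}.
\end{align}
\end{lem}

\subsection{A norm for random functions}
Let $\Hs_t$ be the Hilbert space of complex functions on $\R^2$ with the inner product
\begin{align*}
\ip{f,g}_t:=t\int_{\R^2}\d x\,f(x)\overline{g(x)}\,e^{2|x|/\sqrt t}.
\end{align*}
The norm $\norm{\hk_t}_t$ does not depend on $t$, and
\begin{align}\label{e.easy}
|\mass(f)|\le c\norm f_t,\qquad\norm f_t\le(t/t')^{1/2}\norm f_{t'}\ \text{ for }t'\le t.
\end{align}
The following bounds are proven in the appendix.

\begin{lem}\label{l.mom}
Fix $n\ge2$, and let $\beta_1,\ldots,\beta_n$ have level at most $x$.
\begin{enumerate}
\item There are constants $s(n)$ and $c$, independent of $x$, with the following property. If $t\ge\e^2$, $u\in[t/2,t]$, and $s:=\log(1/t)-2x\ge s(n)$, then $\E\bigotimes_iW^{\beta_i}_{0,u}$ has norm at most $cs^{-n/8}$ on $\Hs_t^{\otimes n}$.
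\item For fixed $x$ and all $u\le1$, the operator $\E\bigotimes_iZ^{\beta_i}_{0,u}$ has norm at most $c$ on $\Hs_1^{\otimes n}$.
\end{enumerate}
\end{lem}

Let $n$ be even, let $U$ be an $\Hs_t$-valued random variable with finite moments, and let $U'$ be an independent copy. Define
\begin{align}\label{e.tn}
\tn U_{n,t}:=\big(\E|\ip{U,U'}_t|^n\big)^{1/2n}=\big\Vert\E\big[U^{\otimes n/2}\otimes\bar U^{\otimes n/2}\big]\big\Vert_{\Hs_t^{\otimes n}}^{1/n}.
\end{align}

\begin{lem}\label{l.norm}
The quantity $\tn\cdot_{n,t}$ satisfies the triangle inequality and increases with $n$. For a random scalar $X$ with $|X|\le1$,
\begin{align*}
\tn{XU}_{n,t}\le\tn U_{n,t},\qquad(\E|\mass(U)|^n)^{1/n}\le c\tn U_{n,t}.
\end{align*}
If a linear map $K$ is deterministic, or is a random kernel independent of $U$, then
\begin{align*}
\tn{UK}_{n,t}\le\tn U_{n,t'}\,\big\Vert\E\big[K^{\otimes n/2}\otimes\bar K^{\otimes n/2}\big]\big\Vert^{1/n}_{\Hs_{t'}^{\otimes n}\to\Hs_t^{\otimes n}}.
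\end{align*}
\end{lem}

\begin{proof}
Let $(U_i')_i$ be an independent copy of $(U_i)_i$. H\"older's inequality gives
\begin{align*}
\norm{\E[U_1\otimes\cdots\otimes U_n]}^2=\E\prod_i\ip{U_i,U_i'}_t\le\prod_i\tn{U_i}_{n,t}^2.
\end{align*}
The triangle inequality follows by expanding the tensor power of a sum. The monotonicity and the bound on $XU$ follow from the first expression in \eqref{e.tn}. The other two bounds follow from the second.
\end{proof}

Finally, heat flow contracts functions of zero mass. For $u\in[t/2,t]$ we have $\norm{\hk_u(\cdot-x)-\hk_u}_t\le c\,|x|t^{-1/2}e^{|x|/\sqrt t}$. Integrating against $|f|$ and using the Cauchy--Schwarz inequality shows that $\norm{f*\hk_{t-t/L}}_t\le cL^{-1/2}\norm f_{t/L}$ when $L\ge4$ and $\mass(f)=0$. We fix a universal $L\ge4$ so large that, for all $f\in\Hs_{t/L}$,
\begin{align}\label{e.contract}
\norm{f*\hk_{t-t/L}-\mass(f)\hk_t}_t\le\tfrac14\norm f_{t/L}.
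\end{align}

\section{The small times}\label{s.small}

Let $J$ be the largest integer with $L^{-J}\ge\e^2$. Set $t_j:=L^{-j}$ for $0\le j\le J$, and set $t_{J+1}:=0$ and $\hk_0:=\delta_0$. Time increases as $j$ decreases. Let $\mathcal F_t$ be generated by the noise up to time $t$, and let $D_r\subset\C^2$ be the closed bidisk of radius $r$ about $0$.

\begin{prop}\label{p.stable}
For every $A>0$ there are an even $n$ and constants $s_*,c$ such that the following holds. Take $x\in\R$, $\rho\in(0,1)$, and $0\le k<l\le J+1$. Put $s_j:=\log(1/t_j)-2x$ and assume $s_k\ge s_*$. Let $\beta(w)$ be holomorphic on $D_1$ with level at most $x$. If $l=J+1$, let $U(w)=\delta_0$. Otherwise, let $U(w)\in\Hs_{t_l}$ be $\mathcal F_{t_l}$-measurable and holomorphic on $D_1$, with
\begin{align*}
\mass(U(w))=1,\qquad\tn{U(w)-\hk_{t_l}}_{n,t_l}\le1.
\end{align*}
Put $M_j(w):=\mass(U(w)Z^{\beta(w)}_{t_l,t_j})$ and $V_j(w):=U(w)Z^{\beta(w)}_{t_l,t_j}/M_j(w)$. Then there is an event $\Omega\in\mathcal F_{t_k}$ with $\P[\Omega^{\mathrm c}]\le c\rho^{-2}s_k^{-A}$ such that, for all $w\in D_{1-\rho}$:
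\begin{enumerate}
\item on $\Omega$, we have $|M_j(w)/M_{j+1}(w)-1|\le s_j^{-1/16}\le\frac12$ for $k\le j<l$;
\item $\tn{\ind_\Omega(V_k(w)-\hk_{t_k})}_{n,t_k}$ is at most $1$, and is at most $cs_k^{-1/8}$ if $U=\hk_{t_l}$.
\end{enumerate}
\end{prop}

\begin{proof}
Take an even $n\ge16(A+5)$. Let $r_l:=1$ and $r_j:=r_{j+1}-\rho s_j^{-2}$. Since $s_{j+1}-s_j=\log L$, we have $r_k\ge1-\rho$ when $s_*$ is large. Put $\mu_j:=M_j/M_{j+1}$. Let $\Omega_l$ be the whole probability space, and define, for $j=l-1,\ldots,k$,
\begin{align*}
\Omega_j:=\Omega_{j+1}\cap\Big\{\sup_{D_{r_j}}|\mu_j-1|\le s_j^{-1/16}\Big\},\qquad
a_j:=\sup_{w\in D_{r_j}}\tn{\ind_{\Omega_j}(V_j(w)-\hk_{t_j})}_{n,t_j}.
\end{align*}
Define $a_l$ in the same way, with $a_l:=0$ if $l=J+1$. On $\Omega_j\in\mathcal F_{t_j}$, the function $V_j$ is holomorphic on $D_{r_j}$ and has mass one. We show by downward induction that $a_j\le1$.

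Assume $a_{j+1}\le1$ and put $Y:=\ind_{\Omega_{j+1}}V_{j+1}W^{\beta}_{t_{j+1},t_j}$. We claim that
\begin{align}\label{e.Y}
\tn{Y(w)}_{n,t_j}\le cs_j^{-1/8},\qquad w\in D_{r_{j+1}}.
\end{align}
For $j<J$, this follows from \eqref{e.easy} and Lemmas~\ref{l.mom}(a) and \ref{l.norm}. For $j=J$ we have $Y=W^\beta_{0,t_J}(0,\cdot)$. Here the overlaps in \eqref{e.Wmom} are bounded because $t_J<L\e^2$, every graph has at least $n/2$ edges, and $|\beta|^2\le c/s_J$ by \eqref{e.level}. Hence the $n$-point function of $Y$ is at most $cs_J^{-n/2}\hk_{t_J}^{\otimes n}$ in absolute value, which gives \eqref{e.Y}.

On $\Omega_{j+1}$, we have $\mu_j=1+\mass(Y)$ and
\begin{align*}
\mu_j\,(V_j-\hk_{t_j})=(V_{j+1}-\hk_{t_{j+1}})*\hk_{t_j-t_{j+1}}+Y-\mass(Y)\hk_{t_j}.
\end{align*}
On $\Omega_j$ we have $|\mu_j|\ge\frac12$. So \eqref{e.contract}, \eqref{e.Y}, and Lemma~\ref{l.norm} give
\begin{align*}
a_j\le\tfrac12a_{j+1}+cs_j^{-1/8}.
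\end{align*}
For large $s_*$ this closes the induction. When $a_l=0$, it also gives $a_k\le cs_k^{-1/8}$.

It remains to bound the probability of failure. The function $|\mass(Y)|^n$ is subharmonic in each variable. By the Poisson formula, its supremum on $D_{r_j}$ is at most $4(r_{j+1}-r_j)^{-2}$ times its average over the torus $|w_1|=|w_2|=r_{j+1}$. Markov's inequality and \eqref{e.Y} give
\begin{align*}
\P[\Omega_{j+1}\setminus\Omega_j]\le c\rho^{-2}s_j^4\,s_j^{-n/8}s_j^{n/16}\le c\rho^{-2}s_j^{-A-1}.
\end{align*}
Sum over $j\ge k$ and take $\Omega:=\Omega_k$.
\end{proof}

\section{Averaged partition functions}\label{s.avg}

We next prove convergence for smooth initial data. Consider a finite list of indices $a$, each equipped with
\begin{itemize}[leftmargin=22pt]
\item a time $\tau_a\in[0,1)$ and a complex function $g_a$ bounded by a Gaussian;
\item an angle $\psi_a\in\R$ and a step function $z_a:[0,1]\to\C$;
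\item one of finitely many independent copies of $\xi$.
\end{itemize}
Let $Z^a$ be the kernel driven by that copy with the inverse temperature $\bc\exp(i\psi_a+z_a(t)/\Lambda)$ at time $t$. It is defined by composing kernels over the intervals on which $z_a$ is constant. Put $X^a_\e:=\mass(g_aZ^a_{\tau_a,1})$. We assume the list is closed under complex conjugation, which sends $(g,\psi,z)$ to $(\bar g,-\psi,\bar z)$. Define the \textbf{interaction table}
\begin{align}\label{e.table}
\theta_{ab}(t):=\begin{cases}z_a(t)+z_b(t)&\text{if $a,b$ use the same noise and }\psi_a+\psi_b\in2\pi\Z,\\ \infty&\text{otherwise.}\end{cases}
\end{align}

\begin{prop}\label{p.avg}
The vector $X_\e=(X^a_\e)_a$ converges in law as $\e\to0$. The limit depends only on $(\tau_a,g_a)_a$, the pairing of conjugate indices, and the interaction table. In particular, it does not depend on $\varphi$.
\end{prop}

\begin{proof}
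The vectors are tight by Lemma~\ref{l.mom}(b). That lemma also shows that restricting the mass to a ball of radius $R$ changes $X_\e$ by an amount that tends to $0$ in $L^2(\P)$ as $R\to\infty$, uniformly in $\e$. So we may replace $\mass$ by integration against the indicator $g'$ of a ball.

Take two independent systems $X$ and $\tilde X$ with the same data in the sense of the statement, along arbitrary sequences $\e,\tilde\e\to0$. Let $h$ be a bounded function with three bounded derivatives. It suffices to show that every subsequential limit of $\E h(X)-\E h(\tilde X)$ is zero. Partition $[0,1]$ into intervals of lengths $d_i\le d$, whose endpoints include all the $\tau_a$ and all the jumps of the step functions. Let $Z^a_i$ be the kernel over the $i$th interval.

\emph{Step 1: reduction to matrices.} If $a,b$ use the same noise, then
\begin{align*}
\Lambda-\frac{4\pi}{\beta_a\beta_b}=\Lambda\big(1-e^{-i(\psi_a+\psi_b)}e^{-(z_a+z_b)/\Lambda}\big)\longrightarrow\theta_{ab}.
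\end{align*}
By \eqref{e.Zmom} and Lemma~\ref{l.two}, $\E[Z^a_i\otimes Z^b_i]$ converges strongly to a limit determined by the table. If $a,b$ use different noises, this operator is the heat semigroup, in agreement with $\theta_{ab}=\infty$.

Let $\Pi_K$ be the projection onto the first $K$ elements of a real orthonormal basis of $L^2(\R^2)$. Define $X_K$ by replacing each $Z^a_i$ with the matrix $A^a_i:=\Pi_KZ^a_i\Pi_K$. Expand $\E|X^a-X^a_K|^2$ into four terms. Each is a matrix element of the product of the operators $\E[Z^a_i\otimes\bar Z^a_i]$, with one of $1\otimes1$, $\Pi_K\otimes1$, $1\otimes\Pi_K$, $\Pi_K\otimes\Pi_K$ inserted around the factors. All four have the same limit as $\e\to0$ and then $K\to\infty$. Hence
\begin{align}\label{e.trunc}
\lim_{K\to\infty}\limsup_{\e\to0}\E|X-X_K|^2=0,
\end{align}
and likewise for $\tilde X$.

\emph{Step 2: replacement.} Replace $A_i=(A^a_i)_a$ by $\tilde A_i$, one $i$ at a time. Since $\E A_i=\E\tilde A_i$, the vectors before and after the $i$th replacement are $Y+V_i$ and $Y+\tilde V_i$. Here $V_i$ and $\tilde V_i$ are the same linear function of $A_i-\E A_i$ and of $\tilde A_i-\E\tilde A_i$, respectively. Both $Y$ and the coefficients of this linear function are independent of $(A_i,\tilde A_i)$, and the coefficients have bounded second moments.

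Taylor expand $h$ around $Y$. The first-order terms have mean zero. The second-order terms differ in mean by $o(1)$ as $\e,\tilde\e\to0$ with $K$ fixed, because the covariances of the entries of $A_i$ and of $\tilde A_i$ have the same limits. This includes covariances with conjugated entries, as the list is closed under conjugation. Therefore
\begin{align}\label{e.lind}
|\E h(X_K)-\E h(\tilde X_K)|\le o(1)+c\sum_i\big(\E|V_i|^3+\E|\tilde V_i|^3\big).
\end{align}

\emph{Step 3: the remainder.} Let $n\in\{2,4\}$. We have $V^a_i=0$ if the $i$th interval precedes $\tau_a$. Otherwise, $\E|V^a_i|^n$ is a matrix element of a product of $n$th moment operators, the $i$th one centered, with $\Pi_K^{\otimes n}$ inserted around the factors. Pass to a subsequence along which all these operators converge weakly. By domination and Proposition~\ref{p.known}(b), each limit $T$ satisfies $|Tf|\le\Q^n|f|$, or $|Tf|\le\W^n|f|$ in the centered case. For fixed $K$ only finite matrices are involved, so we may pass to the limit in the product. Sending $K\to\infty$ then removes the projections. By the semigroup property and Proposition~\ref{p.known}(c) with $p=20$, for some $u,u'\le1$,
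\begin{align*}
\lim_{K\to\infty}\lim_{\e,\tilde\e\to0}\E|V^a_i|^n\le\big\langle|g_a|^{\otimes n},\Q^n(u)\W^n(d_i)\Q^n(u')g'^{\otimes n}\big\rangle\le c\,d_i^{\,9(n+2)/40}.
\end{align*}
Since $\E|V|^3\le(\E|V|^2\,\E|V|^4)^{1/2}$, the corresponding bound for the third moment is $c\,d_i^{9/8}$. The same holds for $\tilde V_i$. By \eqref{e.trunc} and \eqref{e.lind}, the limit of $|\E h(X)-\E h(\tilde X)|$ is at most $c\,d^{1/8}$, and $d$ is arbitrary.
\end{proof}

\section{Local limit, proof of Theorem~\ref{t.local}(a)--(b)}\label{s.local}

Fix $\psi$, and abbreviate $Z^{\bc\exp(i\psi+z/\Lambda)}$ to $Z^z$. In Section~\ref{s.exist} we will need different temperatures before and after time $t_1=1/L$, so we work with two variables. For $1\le l\le J+1$ and $j\le l$, set
\begin{align*}
M^l_j(z):=\mass\big(\hk_{t_l}Z^z_{t_l,t_j}\big),\qquad H_l(z_1,z_2):=\mass\big(\hk_{t_l}Z^{z_1}_{t_l,t_1}Z^{z_2}_{t_1,1}\big).
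\end{align*}
We write $\infty$ for the index $l=J+1$. Then $H_\infty(z,z)=M^\infty_0(z)=\PF(e^{i\psi+z/\Lambda})$. In this section Proposition~\ref{p.stable} is used with $A=2$ and $\rho=\frac12$.

The first lemma says that the factor from the small times is nearly constant on the window.

\begin{lem}\label{l.flat}
Fix $R$. For large $k$ and all $l>k$, with probability at least $1-c/k$, we have $M^l_k(0)\neq0$ and
$\sup_{|z|\le R}|M^l_k(z)/M^l_k(0)-1|\le ck^{-1/16}$.
\end{lem}

\begin{proof}
For each $j\in[k,l)$, put $\sigma:=j\log L$ and apply Proposition~\ref{p.stable} from time $t_l$ to time $t_j$, with $z=\sigma w_1/4$ and $x=\sigma/4$. Then $s_j=\sigma/2$. With probability at least $1-cj^{-2}$, the ratio $\mu_j:=M^l_j/M^l_{j+1}$ satisfies $|\mu_j-1|\le cj^{-1/16}$ on $|z|\le\sigma/8$. Cauchy's estimate gives $|\log\mu_j(z)-\log\mu_j(0)|\le cj^{-17/16}$ for $|z|\le R$. Sum over $j$.
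\end{proof}

\begin{lem}\label{l.approx}
For every $\delta>0$, we have $\lim_{l\to\infty}\limsup_{\e\to0}\P[\operatorname{dist}([H_\infty],[H_l])>\delta]=0$. Moreover, $\norm{H_\infty}_{(1)}/\sup_{|z|\le1}|H_\infty(z,z)|$ is tight as $\e\to0$.
\end{lem}

\begin{proof}
Take $R$ large, then $k$ large, then $l$ large. Apply Proposition~\ref{p.stable} from time $0$ to time $t_l$, with $z_1=4Rw_1$. This gives an event $\Omega_1$ and a function $E(z_1):=\ind_{\Omega_1}(V_l-\hk_{t_l})$. It has zero mass, is holomorphic on $|z_1|\le2R$, and satisfies $\tn E_{n,t_l}\le1/\lambda$ with $\lambda:=l^{1/8}/c$. On $\Omega_1$,
\begin{align}\label{e.split}
H_\infty=M^\infty_l(z_1)\,(H_l+B),\qquad B:=\mass\big(E(z_1)Z^{z_1}_{t_l,t_1}Z^{z_2}_{t_1,1}\big).
\end{align}

To show that $B$ is negligible relative to $H_l$, we amplify $E$ using the second complex variable. Apply Proposition~\ref{p.stable} from time $t_l$ to time $t_k$, with
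\begin{align*}
z_1=2Rw_1,\qquad U(w):=\hk_{t_l}+\lambda w_2E(z_1),
\end{align*}
and call the resulting event $\Omega_2$. The mass at time $t_k$ has the form $a(z_1)+w_2b(z_1)$, where $a=M^l_k$. On $\Omega_2$ it does not vanish for $|z_1|\le R$ and $|w_2|\le\frac12$. This forces $|b|\le2|a|$. Next, Proposition~\ref{p.stable}(b), \eqref{e.easy}, and Lemmas~\ref{l.mom}(b) and \ref{l.norm} give
\begin{align*}
\E\Big[\ind_{\Omega_2}\Big|\frac{H_l+\lambda w_2B}{a+w_2b}\Big|^2\Big]\le c(k,R),\qquad(z_1,z_2)\in D_R,\ |w_2|\le\tfrac12.
\end{align*}
Use this with $w_2=0$ and $w_2=\frac12$, and apply Cauchy's formula. We obtain
\begin{align}\label{e.HB}
\E\big[\ind_{\Omega_2}\norm{H_l/a}_{(R/2)}^2\big]\le c(k,R),\qquad\E\big[\ind_{\Omega_2}\norm{B/a}_{(R/2)}^2\big]\le c(k,R)\lambda^{-2}.
\end{align}

We also need a lower bound. Apply Proposition~\ref{p.stable} from time $t_l$ to time $1$ at the single point $z=-R/4$. With probability at least $1-cR^{-2}$, where $c$ does not depend on $R$,
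\begin{align}\label{e.lower}
|H_l(z,z)/a(z)|=|M^l_0(z)/M^l_k(z)|\ge2^{-k}.
\end{align}

Put $h_l:=H_l/a(0)$ and $h_\infty:=H_\infty/(a(0)M^\infty_l(0))$. Combine \eqref{e.split}--\eqref{e.lower} with Lemma~\ref{l.flat} for $M^l_k$ and for $M^\infty_l$. Given $\delta'>0$, we can choose $R$ arbitrarily large, then $k$, and then a constant $C$, so that for all large $l$ and small $\e$, with probability at least $1-\delta'$,
\begin{align*}
\norm{h_l}_{(R/2)}\le C,\qquad|h_l(-\tfrac R4,-\tfrac R4)|\ge2^{-k-1},\qquad\norm{h_\infty-h_l}_{(R/2)}\le Cl^{-1/16}.
\end{align*}
By Montel's theorem and the identity theorem, the first two bounds imply that $\sup_{|z|\le1}|h_l(z,z)|$ is at least a positive constant depending only on $C,k,R$. Both claims now follow from the third bound.
\end{proof}

We can now prove the convergence in Theorem~\ref{t.local}, together with Parts (a) and (b). Fix $l$. The second moments of $H_l$ are locally bounded by Lemma~\ref{l.mom}(b), so $H_l$ is tight among entire functions. By Proposition~\ref{p.avg}, it converges in law to an entire function $\mathcal H_l$. Proposition~\ref{p.stable} gives $|H_l(-x,-x)|\ge2^{-l}$ with probability at least $1-cx^{-2}$ for large $x$, so $\mathcal H_l\not\equiv0$ almost surely. By Lemma~\ref{l.approx}, the laws of $[H_\infty]$ are Cauchy in the Prokhorov metric as $\e\to0$. Hence $[H_\infty]$ converges in law to some $[\mathcal H]$, which is also the limit in law of $[\mathcal H_l]$ as $l\to\infty$. The second claim of Lemma~\ref{l.approx} shows that $\mathcal H(z,z)\not\equiv0$ almost surely. We may therefore restrict to the diagonal, which gives the convergence in the theorem. The same argument applies jointly to finitely many angles.

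For $\psi\notin\pi\Z$, the only finite entries of the table \eqref{e.table} pair a value of $H_l$ with a conjugated value, and they have the form $z+\bar z'$. They do not depend on $\psi$, and they do not change when an imaginary constant is added to both $z$ and $z'$. By Proposition~\ref{p.avg}, the law of $[\mathcal H]$ does not depend on $\psi$, and
\begin{align}\label{e.sym}
[\mathcal H(\cdot+iy_1,\cdot+iy_2)]=[\mathcal H]\ \text{ in law},\qquad y_1,y_2\in\R.
\end{align}
This proves Part (b), with $F(z):=\mathcal H(z,z)$. For distinct angles in $(0,\pi)$, the entries between different angles are $\infty$. The table is thus the same as if each angle used its own copy of the noise. This proves Part (a).

\section{Circle law, proof of Theorem~\ref{t.main}}\label{s.circle}

\subsection{Counting zeros}
For a set $S\subset\R$, let $\mathcal N(S)$ be the number of zeros of $z\mapsto\PF(e^{i\psi+z/\Lambda})$ with $\Re z\in S$ and $|\Im z|\le1$.

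\begin{lem}\label{l.count}
Fix $X\ge0$ and $A>0$. For all $R\ge1$, uniformly in $\psi$ and small $\e$,
\begin{align*}
\E\big[\mathcal N([-R,X])^3\big]\le cR^6,\qquad\E\big[\mathcal N((-\infty,-R])\big]\le cR^{-A}.
\end{align*}
\end{lem}

\begin{proof}
We first show that, for every $A$ and large $R$,
\begin{align}\label{e.tail}
\P\big[\mathcal N([-R,X])>cR^2\big]\le cR^{-A}.
\end{align}

Suppose $R\le\Lambda/10$. Let $\mathcal D$ be the closed disk with center $-R$ and radius $R+X+1$. Apply Proposition~\ref{p.stable} from time $0$, with $z=-R+2(R+X+1)w_1$, $x=R+2X+2$, $\rho=\frac12$, and the smallest $k$ for which $s_k\ge R$. Then $k\le cR$ and $k\le J$. On the resulting event $\Omega$, the function $f:=M^\infty_0/M^\infty_k$ is holomorphic on $\mathcal D$ and has the same zeros there as $M^\infty_0$. Since $\Re z\le X+1$ on $\mathcal D$, Proposition~\ref{p.stable}(b), \eqref{e.easy}, and Lemma~\ref{l.mom}(b) give $\E[\ind_\Omega|f(z)|^2]\le c/t_k\le e^{cR}$. A second application of the proposition, from time $0$ to time $1$ at the point $z=-R$, gives $|f(-R)|\ge2^{-k}$ with probability at least $1-cR^{-A}$. In Jensen's formula on $\mathcal D$, each zero that we count has weight at least $1/(cR)$. Markov's inequality for the average of $|f|^2$ over $\partial\mathcal D$ now gives \eqref{e.tail}.

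Suppose $R>\Lambda/10$. On the circle $|\omega|=e^{(X+1)/\Lambda}$ we have $\E|\PF(\omega)|^2\le c\e^{-2}$, by \eqref{e.Y} for $j=J$, \eqref{e.easy}, and Lemma~\ref{l.mom}(b). Since $\PF(0)=1$, Jensen's formula bounds $\mathcal N([-R,X])$ by $\Lambda/2$ times the logarithm of the average of $|\PF|^2$ over this circle. Markov's inequality again gives \eqref{e.tail}.

The count $\mathcal N([-R,X])$ increases with $R$, so \eqref{e.tail} with $A>6$ gives the first bound of the lemma. Next, apply Proposition~\ref{p.stable} from time $0$ to time $1$ with $z=-R+Rw_1/2$ and $\rho=\frac12$. It shows that $\mathcal N([-R-1,-R])=0$ with probability at least $1-cR^{-A}$, for every $A$. H\"older's inequality and summation over unit intervals give the second bound.
\end{proof}

\subsection{The law of large numbers}
By Theorem~\ref{t.local}(b), Lemma~\ref{l.count}, and Fatou's lemma, the zeros of $F$ have an intensity of the form $\nu(\d x)\,\d y$. The measure $\nu$ is finite on half-lines $(-\infty,x]$ and satisfies $\nu((-\infty,-R])\le cR^{-A}$. We take this as the definition of $\nu$, so Theorem~\ref{t.local}(c) holds.

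Let $\chi(y):=(1-|y|)_+$, take a continuous $a$ on $\R/2\pi\Z$ and $g\in C_{\mathrm c}(\R)$, and put
\begin{align*}
N(\psi):=\sum_{z:\,\PF(e^{i\psi+z/\Lambda})=0}g(\Re z)\chi(\Im z).
\end{align*}
These variables are bounded in $L^3(\P)$ by Lemma~\ref{l.count}. Since $\PF$ is real on $\R$, we have $N(-\psi)=N(\psi)$. Theorem~\ref{t.local} therefore gives $\E N(\psi)\to\int g\,\d\nu$ and $\operatorname{Cov}(N(\psi),N(\psi'))\to0$ for almost all $\psi,\psi'$. By dominated convergence,
\begin{align*}
\int_0^{2\pi}\d\psi\,a(\psi)N(\psi)\longrightarrow\int_0^{2\pi}\d\psi\,a(\psi)\cdot\int g\,\d\nu\quad\text{in }L^2(\P).
\end{align*}
On the other hand, integrating the contribution of each zero gives
\begin{align}\label{e.unfold}
\int_0^{2\pi}\d\psi\,a(\psi)N(\psi)=\frac1\Lambda\sum_{\omega:\,\PF(\omega)=0}g(\Lambda\log|\omega|)\int_\R\d y\,\chi(y)\,a(\arg\omega-y/\Lambda).
\end{align}
Take $a=1$ and an indicator $g$ in this identity. Lemma~\ref{l.count} then gives
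\begin{align}\label{e.global}
\E\,\#\{\text{zeros with }\Lambda\log|\omega|\le X\}\le c\Lambda,\qquad
\E\,\#\{\text{zeros with }\Lambda\log|\omega|\le-R\}\le c\Lambda R^{-A}.
\end{align}
The last integral in \eqref{e.unfold} is $a(\arg\omega)+o(1)$ uniformly. With the first bound in \eqref{e.global}, this proves \eqref{e.main} for $f(\psi,x)=a(\psi)g(x)$. Uniform approximation extends it to compactly supported $f$, and the second bound extends it to the stated class. Taking $R=\Lambda^\delta$ and $A>1/\delta$ in \eqref{e.global} gives the zero-free disk.

\subsection{Existence of zeros}\label{s.exist}
It remains to prove that $\nu\ne0$. We use the following form of a classical argument of Hartogs, proven in the appendix.

\begin{lem}\label{l.hartogs}
Let $f$ be entire on $\C^2$. Suppose that $f(\cdot,w)$ has no zeros for almost every $w$ on some straight line in $\C$. Then, for every $w\in\C$, the function $f(\cdot,w)$ has no zeros or vanishes identically.
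\end{lem}

Fix $\psi\notin\pi\Z$. For $z,y\in\C$, let
\begin{align*}
G_\e(z,y):=\mass\big(\hk_{t_1}(\cdot-(y,0))\,Z^z_{t_1,1}\big),
\end{align*}
where the Gaussian is continued analytically in $y$. This Gaussian has mass one and $\Hs_1$ norm at most $ce^{c|y|^2}$. By Lemmas~\ref{l.mom} and \ref{l.norm}, for fixed $R$ and large $x$,
\begin{align}\label{e.G}
\E|G_\e(z,y)|^4\le ce^{c|y|^2}\ \text{ if }\Re z\le R,\qquad
\E|G_\e(z,y)-1|^2\le ce^{c|y|^2}x^{-1/4}\ \text{ if }\Re z\le-x.
\end{align}
By Proposition~\ref{p.avg}, $G_\e$ converges in law to an entire function $G$ on $\C^2$, which also obeys \eqref{e.G}. In particular, $G(-x,\cdot)\to1$ locally uniformly in probability as $x\to\infty$. So, almost surely, $G(\cdot,y)\not\equiv0$ for every $y$. The law of $G$ is invariant under real translations of $y$. For real $y$, \eqref{e.two} gives
\begin{align}\label{e.cov}
\E\big[(G(0,y)-1)\overline{(G(0,0)-1)}\big]=4\pi\int_{0<a<b<1-t_1}\d a\,\d b\;\hk_{2(t_1+a)}((y,0))\,\mathsf j(b-a).
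\end{align}
To justify this, restrict the mass to a ball as in the proof of Proposition~\ref{p.avg}, apply Lemma~\ref{l.two}, and let the radius grow; the first bound in \eqref{e.G} provides uniform integrability. The right-hand side of \eqref{e.cov} is positive and tends to $0$ as $|y|\to\infty$.

Assume now that $\nu=0$, so that $\mathcal H(z,z)$ almost surely has no zeros. We derive a contradiction in three steps.

\emph{Step 1: $\mathcal H$ has no zeros in $\C^2$.} By \eqref{e.sym} and Fubini's theorem, almost surely $z\mapsto\mathcal H(z,z+w)$ has no zeros for almost every $w\in i\R$. By Lemma~\ref{l.hartogs}, the zero set of $\mathcal H$ is a union of complex lines $\{z_2-z_1=w\}$.

Apply Proposition~\ref{p.stable} from time $0$ to time $t_1$ at the point $z_1=-x$. With Lemma~\ref{l.mom}(b), it gives an event $\Omega$ of probability at least $1-c/x$ such that
\begin{align}\label{e.HG}
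\E\Big[\ind_\Omega\Big|\frac{H_\infty(-x,z_2)}{M^\infty_1(-x)}-G_\e(z_2,0)\Big|^2\Big]\le cx^{-1/4},\qquad\Re z_2\le R.
\end{align}
By \eqref{e.G}, \eqref{e.HG}, and Cauchy's formula, the inequality
\begin{align*}
\sup_{|w|\le R}|H_\infty(-x,-x+w)-H_\infty(-x,-x)|\le\tfrac12|H_\infty(-x,-x)|
\end{align*}
holds with a probability that tends to $1$ as $x\to\infty$, uniformly in $\e$. This is a closed condition in $\mathcal P_2$, so the same is true of $\mathcal H$. Since $\mathcal H(-x,-x)\ne0$, it excludes the lines with $|w|\le R$. As $R$ is arbitrary, $\mathcal H$ almost surely has no zeros.

\emph{Step 2: $G$ has no zeros in $\C^2$.} By \eqref{e.HG}, $[\mathcal H(-x,\cdot)]$ converges in law to $[G(\cdot,0)]$ as $x\to\infty$. By Step 1 and Hurwitz's theorem, $G(\cdot,0)$ almost surely has no zeros. By translation invariance and Fubini's theorem, almost surely $G(\cdot,y)$ has no zeros for almost every real $y$. Lemma~\ref{l.hartogs} extends this to all $y\in\C$.

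\emph{Step 3: the contradiction.} By \eqref{e.G}, $|G(0,y)|^4e^{-C|y|^2}$ is almost surely integrable over $\C$ for a large constant $C$. So $G(0,\cdot)$ has order at most two. It has no zeros, and Hadamard's theorem gives
\begin{align*}
G(0,y)=G(0,0)\exp(b_1y+b_2y^2)
\end{align*}
with random $b_1,b_2\in\C$. Translation by a real $u$ preserves the law of $G$ and replaces $b_1$ by $b_1+2b_2u$. Hence $b_2=0$ almost surely. It then replaces $\log|G(0,0)|$ by $\log|G(0,0)|+u\Re b_1$, so $\Re b_1=0$ almost surely. Consequently
\begin{align*}
\frac1T\int_0^T\d y\,G(0,y)\longrightarrow G(0,0)\ind_{\{b_1=0\}}\quad\text{almost surely, as }T\to\infty.
\end{align*}
Since the covariance \eqref{e.cov} tends to $0$, the same average converges to $1$ in $L^2(\P)$. Thus $G(0,0)=1$ almost surely. This contradicts the positivity of \eqref{e.cov} at $y=0$. Therefore $\nu\ne0$, and the proof of Theorem~\ref{t.main} is complete.

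\appendix
\section{}

Let $\mathsf G_\lambda(r)=K_0(\sqrt\lambda|r|)/2\pi$ be the kernel of $(\lambda-\Delta)^{-1}$ on $\R^2$, and put $\phi:=\sqrt\Phi$, a unit vector in $L^2(\R^2)$. A dilation shows that $\Phi_\e^{1/2}(\lambda-\Delta)^{-1}\Phi_\e^{1/2}$ is unitarily equivalent to the operator $T_\e(\lambda)$ with kernel $\phi(x)\mathsf G_\lambda(\e(x-y))\phi(y)$. Recall that $\frac12\Delta$ on $\R^4$ acts as $\Delta$ in the relative coordinate.

\begin{proof}[Proof of Lemma~\ref{l.mom}]
By domination we may take every $\beta_i$ equal to $\sqrt\kappa$, with $\kappa:=\bc^2e^{2x/\Lambda}$. For Part (a), diffusive scaling reduces to $t=1$, with the same $\kappa$ and with $\e$ replaced by $\e':=\e/\sqrt t\le1$. Norms are on $L^2(\R^{2n})$ until we add the weights.

Write $\mathcal G:=(1-\frac12\Delta)^{-1}$. Take the Fourier transform in all variables other than the relative coordinate of $\alpha$. This gives $\norm{v_\alpha\mathcal G}\le c$ and $\norm{v_\alpha\mathcal Gv_\alpha}\le\norm{T_{\e'}(1)}$. Since $\mathsf G_1(r)\le\frac1{2\pi}\log_+(1/|r|)+c$, the last norm is at most $(\log\e'^{-2}+c)/4\pi$. By \eqref{e.level}, $\kappa^{-1}-\norm{v_\alpha\mathcal Gv_\alpha}\ge(s-c)/4\pi$. So, for large $s$,
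\begin{align*}
\mathcal J_\alpha:=\sum_{m\ge0}\kappa^{m+1}(v_\alpha\mathcal Gv_\alpha)^m\quad\text{satisfies}\quad\norm{\mathcal J_\alpha}\le c/s.
\end{align*}
Expand \eqref{e.Wmom} in powers of $\kappa$, order the interactions in time, and group consecutive equal pairs. This gives an identity of nonnegative kernels,
\begin{align*}
\int_0^\infty\d u\,e^{-u}\W^{n,\e'}_\kappa(u)=\sum\mathcal Gv_{\alpha_1}\mathcal J_{\alpha_1}(v_{\alpha_1}\mathcal Gv_{\alpha_2})\mathcal J_{\alpha_2}\cdots\mathcal J_{\alpha_m}v_{\alpha_m}\mathcal G.
\end{align*}
The sum runs over sequences of pairs, consecutive ones distinct, that cover $\{1,\ldots,n\}$. In particular $m\ge n/2$. By Proposition~\ref{p.known}(a), its norm is at most $cs^{-n/2}$ for large $s$. The same expansion without the covering constraint shows that $\int_0^\infty\d u\,e^{-u}e^{uH}$ is bounded. Hence the self-adjoint operator $H$ in \eqref{e.H} satisfies $H\le1$.

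Abbreviate $\W^{n,\e'}_\kappa$ to $\W$. It is a signed sum of $2^n$ semigroups with self-adjoint generators bounded above by $H$. So $\norm{\partial_u\W(u)}\le c$ on $[\frac12,2]$. For $u\in[\frac12,1]$ and $h\le1$, positivity of the kernels gives
\begin{align*}
\norm{\W(u)}\le\frac1h\Big\Vert\int_u^{u+h}\d u'\,\W(u')\Big\Vert+ch\le\frac{cs^{-n/2}}h+ch.
\end{align*}
Taking $h=s^{-n/4}$ yields $\norm{\W(u)}\le cs^{-n/4}$.

We add the weights by Davies' method \cite{Dav89}. For $q\in\R^{2n}$, conjugating $H$ by $e^{q\cdot x}$ gives $H-q\cdot\nabla+|q|^2/2$, and $q\cdot\nabla$ is skew-adjoint. Hence the kernel $e^{uH}(x,y)e^{q\cdot(x-y)}$ has norm at most $e^{u(1+|q|^2/2)}$. Put $\ell(x,y):=\sum_i|x_i-y_i|$. Summing over $q\in\{\pm2\}^{2n}$ shows that the kernel $e^{uH}e^{2\ell}$ has bounded norm. Since $0\le\W(u)\le e^{uH}$ as kernels,
\begin{align*}
\W(u)e^{\ell}\le\W(u)^{1/2}\,(e^{uH}e^{2\ell})^{1/2}\quad\text{pointwise}.
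\end{align*}
By the Cauchy--Schwarz inequality, the kernel on the left has norm at most $cs^{-n/8}$. This proves Part (a).

For Part (b), fix $t$ so small that $\log(1/t)-2x\ge s(n)$. Undoing the scaling gives $H\le1/t$ for $\e^2\le t$, and the same conjugation argument applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.two}]
The center of mass separates, so it suffices to treat $\Delta+\kappa_\e\Phi_\e$ on $L^2(\R^2)$. By domination and the bound $H\le1/t$ just proven, its semigroup has norm at most $e^{cu}$ at time $u$. Fix a large $\lambda$. The expansion $4\pi\mathsf G_\lambda(r)=\log(4/(\lambda|r|^2))-2\gamma+o(1)$ as $r\to0$ and \eqref{e.Lambda} give, in the Hilbert--Schmidt norm,
\begin{align*}
T_\e(\lambda)=\frac{\Lambda-\log\lambda}{4\pi}\,\phi\otimes\phi+T'+o(1),\qquad\ip{\phi,T'\phi}=0,
\end{align*}
with $T'$ independent of $\e$. Put $\theta_\e:=\Lambda-4\pi/\kappa_\e$ and write $\kappa_\e^{-1}-T_\e(\lambda)$ in block form on $\C\phi\oplus\phi^\perp$. The first diagonal block is $(\log\lambda-\theta_\e)/4\pi+o(1)$. The second is $\kappa_\e^{-1}+O(1)$, whose inverse tends to $0$. The off-diagonal blocks are bounded. By the Schur complement formula,
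\begin{align*}
(\kappa_\e^{-1}-T_\e(\lambda))^{-1}\longrightarrow\frac{4\pi}{\log\lambda-\theta}\,\phi\otimes\phi
\end{align*}
in norm, where the limit is $0$ if $\theta=\infty$. Also, $\mathsf G_\lambda(r-\e y)\phi(y)\to\mathsf G_\lambda(r)\phi(y)$ in $L^2(\R^4)$. The resolvent identity now gives
\begin{align*}
(\lambda-\Delta-\kappa_\e\Phi_\e)^{-1}\longrightarrow(\lambda-\Delta)^{-1}+\frac{4\pi}{\log\lambda-\theta}\,\mathsf G_\lambda\otimes\mathsf G_\lambda.
\end{align*}
The adjoint of the limit is injective because $\mathsf G_\lambda\notin H^2(\R^2)$, so the limit has dense range. The Trotter--Kato theorem gives strong convergence of the semigroups. Formula \eqref{e.two} follows by comparing Laplace transforms, since that of $\mathsf j$ is $1/\log\lambda$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.hartogs}]
Suppose $f(z_0,w_0)\ne0$. We show that $f(\cdot,w_0)$ has no zeros. The set $O:=\{w:f(z_0,w)\ne0\}$ has a discrete complement, so it is connected. For $w\in O$, expand $1/f(z,w)=\sum_kc_k(w)(z-z_0)^k$. The functions $u_k:=k^{-1}\log|c_k|$, $k\ge1$, are subharmonic on $O$, and Cauchy's estimate bounds them above locally uniformly. By assumption, $u_k\to-\infty$ at almost every point of the line. By Egorov's theorem, the convergence is uniform on a compact subset $S\subset O$ of the line that has positive length.

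Take a domain that is relatively compact in $O$ and contains $S$ and $w_0$. The set $S$ is not polar, so Brownian motion from $w_0$ hits it before leaving this domain with positive probability. The maximum principle then gives $u_k(w_0)\to-\infty$. Thus $1/f(\cdot,w_0)$ is entire.
\end{proof}

\end{document}
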